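\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\x}{\bm x}
\newcommand{\br}{\bar\rho}
\begin{document}
\title{Many-body coalescing and annihilating random walks\\ at and above the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random walks on $\Z^d$ subject to the reaction $kA\to\ell A$, $\ell<k$, with an arbitrary reaction rate. In every case except the binary reaction on the line, we find the exact large-time asymptotics of the density and of all equal-time correlation functions. In particular, we prove that the density for $3A\to\emptyset$ on $\Z$ is asymptotic to $(\ln t/(4\sqrt3\,\pi Dt))^{1/2}$, as predicted by the renormalization group, and that the $n$-point function decays as $t^{-n/2}(\ln t)^{n/2-\binom n3}$. At the critical dimension the amplitude of the density depends neither on the reaction rate nor on the initial condition. The proof uses no duality, monotonicity or correlation inequality.
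\end{abstract}

\section{Introduction}

Reaction-diffusion systems are among the simplest models in which fluctuations overturn the law of mass action. The basic family is the single-species reaction $kA\to\ell A$. Particles diffuse independently, and $k$ of them, on meeting, may be replaced by $\ell<k$. The first question about such a system is how its density $\rho(t)$ decays. The second is how the surviving particles are correlated.

For $k=2$ the subject goes back to Smoluchowski \cite{Sm}. Instantly coalescing or annihilating random walks are dual to the voter model, and much is known about them. Bramson and Griffeath \cite{BG} and Arratia \cite{Ar} found the asymptotics of the density, which is of order $t^{-1/2}$, $t^{-1}\ln t$ and $t^{-1}$ for $d=1$, $d=2$ and $d\ge3$. In one dimension the models are exactly solvable. The correlation functions are Pfaffians on the line \cite{TZ,GPTZ} and, as Povolotsky, Tribe and Zaboronski have recently shown \cite{PTZ}, combinations of two Pfaffians on the ring. In two dimensions Lukins, Tribe and Zaboronski \cite{LTZ} proved that the $n$-point function decays as $t^{-n}(\ln t)^{n-\binom n2}$. See \cite{Yu} for heavy-tailed walks.

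For general $k$, scaling arguments give the critical dimension $d_c=2/(k-1)$ \cite{KMOR}. Above it the density should decay as $t^{-1/(k-1)}$. At $d=d_c$ a logarithmic correction with a universal amplitude is expected. The three-body reaction on the line is therefore critical, and its density should be of order $(\ln t/t)^{1/2}$. This was studied numerically in \cite{bA} and derived heuristically in \cite{Kr}. Lee \cite{Lee} computed the amplitude by the renormalization group, in what has become a standard example of the field theory of reaction-diffusion systems \cite{THV}.

Few of these predictions have been proved, because no useful duality is known for $k\ge3$. Van den Berg and Kesten \cite{BK1,BK2} developed a method that does not need duality and applied it to binary coalescence that is not certain to occur on meeting, for $d\ge3$. Stephenson \cite{St} extended it to $k$-particle reactions which remove one or two particles, under monotonicity assumptions on the rates and for $d\ge2k+4$. Kinetic limits such as \cite{Sz,HR} derive a rate equation for binary reactions, but over a bounded number of mean free times. To our knowledge, even the order of the density for $3A\to\emptyset$ on $\Z$ has not been established.

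Here we prove the predicted law, with its constant, for all $k$ and all $d\ge d_c$. We also find the asymptotics of all equal-time correlation functions. Thus the only case left out is $k=2$, $d=1$, the one to which the Pfaffian formulas belong.

The main difficulty is a lower bound. For $3A\to\emptyset$ an extra particle can destroy two others, so that perturbations multiply and the usual couplings give no useful variance estimate. On the line a diffusive length contains only about $\sqrt{\ln t}$ particles, and the errors of the rate equation are not summable over time scales. One has to exclude that they accumulate into large empty regions. We do this by showing that a small power of a suitably truncated particle count is almost a submartingale across scales.

Section 2 defines the model and states the results. In Section 3 we construct the process from free trajectories and prove an upper bound that is uniform in the initial configuration. Section 4 rules out empty regions. In Section 5 we derive and solve the rate equation, which proves Theorem \ref{thm:density}. Section 6 contains the proof of Theorem \ref{thm:corr} on correlation functions.

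\section{Model, results and discussion}

Fix integers $k\ge2$ and $d\ge1$. Let $\eta_t(x)$ be the number of particles at $x\in\Z^d$ at time $t$. Each particle jumps to each neighbouring site at rate $D>0$. Each set of $k$ particles sharing a site reacts at rate $\lambda\in(0,\infty]$. A reaction removes a random number of its participants. This number is drawn independently from a fixed law on $\{1,\dots,k\}$, whose mean we denote by $m$. When $\lambda=\infty$, sites hold at most $k-1$ particles, and the reaction takes place as soon as a $k$th one arrives.

The reaction $kA\to\ell A$ has $m=k-\ell$. The rule of \cite{GPTZ,PTZ}, in which a pair annihilates with probability $\theta$ and coalesces otherwise, has $k=2$, $\lambda=\infty$ and $m=1+\theta$.

For $\x=(x_1,\dots,x_n)$, the correlation function $\rho_n(\x;t)$ is the expected number of ordered $n$-tuples of distinct particles located at $x_1,\dots,x_n$ at time $t$. For distinct sites it equals $\E\,\eta_t(x_1)\cdots\eta_t(x_n)$. The density is $\rho(t)=\E\eta_t(0)$.

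We assume throughout that the initial law is translation invariant and ergodic, and that for some $K_0$
\begin{equation}\label{eq:ic}
\rho(0)>0,\qquad \rho_n(\x;0)\le K_0^n\quad\text{for all $n$ and $\x$}.
\end{equation}
This covers Bernoulli initial conditions, the fully occupied lattice, every nonzero ergodic law with bounded occupation numbers and, for $\lambda<\infty$, Poisson initial conditions.

Let $p_t(x)$ be the transition probability of one particle. With $1/\infty=0$, put
\begin{equation}\label{eq:def}
G_j(t)=\int_0^t\sum_xp_s(x)^j\,ds,\qquad \Lambda(t)=\frac1\lambda+G_k(t),\qquad
\rho_*(t)=\left(\frac{k!\,\Lambda(t)}{(k-1)\,m\,t}\right)^{\frac1{k-1}}.
\end{equation}
By the local limit theorem, $\sum_xp_s(x)^k\sim k^{-d/2}(4\pi Ds)^{-d(k-1)/2}$. Hence $\Lambda(\infty)$ is finite if $d(k-1)\ge3$, and $\Lambda$ grows logarithmically if $d(k-1)=2$.

\begin{thm}\label{thm:density}
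Let $(k,d)\ne(2,1)$. Then $\rho(t)\sim\rho_*(t)$ as $t\to\infty$. Explicitly,
\[
\rho(t)\sim\begin{cases}
\left(\dfrac{\sqrt3\,\ln t}{4\pi mDt}\right)^{1/2},&k=3,\ d=1,\\[3mm]
\dfrac{\ln t}{4\pi mDt},&k=2,\ d=2,\\[3mm]
\left(\dfrac{k!\,\Lambda(\infty)}{(k-1)\,m\,t}\right)^{1/(k-1)},&d(k-1)\ge3.
\end{cases}
\]
Moreover, the system becomes homogeneous on the diffusive scale: for every $\sigma>0$ and $1\le q<\infty$,
\begin{equation}\label{eq:hom}
(p_{\sigma t}*\eta_t)(0)/\rho_*(t)\longrightarrow1\quad\text{in }L^q.
\end{equation}
\end{thm}

Let $\pi_{\x}(t)$ be the probability that no reaction occurs up to time $t$ in the system consisting of just $n$ particles started at $x_1,\dots,x_n$.

\begin{thm}\label{thm:corr}
Let $(k,d)\ne(2,1)$, and fix $n\ge1$ and $\x\in(\Z^d)^n$. If $\lambda=\infty$, assume that no $k$ of the $x_i$ coincide. Then
\[
\rho_n(\x;t)\sim\rho_*(t)^n\,\pi_{\x}(t)\sim
\begin{cases}c(\x)\,\rho_*(t)^n\,(\ln t)^{-\binom nk},&d(k-1)=2,\\ c(\x)\,\rho_*(t)^n,&d(k-1)\ge3,\end{cases}
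\]
where $c(\x)\in(0,\infty)$ does not depend on the initial condition.
\end{thm}

\begin{rem}
For $m=k$ the two critical amplitudes in Theorem \ref{thm:density} are those predicted in \cite{Lee}. They contain neither $\lambda$ nor the initial density. For the three-body reaction on the line, Theorem \ref{thm:corr} gives the multi-scaling law
\[
\rho_n(\x;t)\sim \mathrm{const}\cdot t^{-n/2}(\ln t)^{\frac n2-\binom n3}.
\]
For instantaneous coalescence or annihilation of pairs, the theorems recover the asymptotics of \cite{BG,Ar} in $d\ge2$ and those of \cite{LTZ}.
\end{rem}

\begin{rem}
The proofs use that the number of particles in a diffusive volume,
\[
N(t)=t^{d/2}\rho_*(t),
\]
tends to infinity. In all our cases $N(t)\ge c\sqrt{\ln t}$ for large $t$. For $(k,d)=(2,1)$ it stays bounded, and the exact solution \cite{TZ,GPTZ} shows that \eqref{eq:hom} fails. So the exception cannot be removed.
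\end{rem}

\begin{rem}
We obtain no rate of convergence, and we do not identify the fluctuations around \eqref{eq:hom}. It would also be interesting to treat particles with exclusion, and to describe the crossover to the final state on a ring when $k\ge3$.
\end{rem}

\section{Free trajectories and the upper bound}

By a change of time we take $D=1$. We write $\gamma=1/(k-1)$, $\langle f,\eta\rangle=\sum_xf(x)\eta(x)$ and $\eta(B)=\sum_{x\in B}\eta(x)$, and we use the maximum norm $|x|$. Positive constants $c,C$ may change from line to line. The function $\Lambda$ is increasing and slowly varying. In particular,
\begin{equation}\label{eq:ratio}
\rho_*(s)\le(t/s)^\gamma\rho_*(t),\qquad s\le t.
\end{equation}
We use the standard bounds, valid for $t\ge1$ and unit lattice vectors $e$,
\begin{equation}\label{eq:heat}
p_t(x)+\sqrt t\,|p_t(x+e)-p_t(x)|\le Ct^{-d/2}e^{-2|x|/\sqrt t},\qquad
p_t(x)\ge c_rt^{-d/2}\ \text{ if }|x|\le r\sqrt t.
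\end{equation}
We also use that the maximal displacement of a walk up to time $t\ge1$, divided by $\sqrt t$, has exponential moments of every order, bounded uniformly in $t$.

\subsection{Construction}

Give every initial particle $i$ an independent random walk $X_i$, its \emph{free trajectory}, which continues after the particle is removed. Give every set $I$ of $k$ particles an independent Poisson clock of rate $\lambda$. We say that $I$ \emph{rings} when its clock strikes while its $k$ free trajectories are at one site. For $\lambda=\infty$, it rings whenever they are at one site. If $I$ rings while all its members are alive, a reaction occurs. The number of victims is then drawn, and the victims are chosen uniformly from $I$. Let $\F_t$ be the history up to time $t$.

This defines the infinite system, by Harris's percolation argument \cite{Ha}. The free particles satisfy the bound in \eqref{eq:ic} at all times. In a time interval of length $s\le1$, link two free particles if both jump and their ranges intersect. The expected number of chains of $n$ distinct linked particles, the first of which visits the origin, is at most
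\[
\big(K_0\,\E[\,|\text{range}|^2;\text{ a jump occurs}]\big)^n\le(CK_0s)^n.
\]
For small $s$ the lattice therefore splits into finite sets which no free particle enters or leaves during the interval, and the dynamics can be run in each of them. It follows that the process is the almost sure local limit of the systems obtained by deleting, at any fixed time, the particles outside a large box. It is also a translation covariant function of the initial configuration and of independent noise, so it is ergodic under spatial shifts.

\subsection{Ring probabilities}

Consider $k$ walks started at $\x=(x_1,\dots,x_k)$, and let $\zeta$ be the first time at which they ring. Define
\[
G^{\x}(t)=\int_0^t\sum_y\prod_{i=1}^kp_s(y-x_i)\,ds,\qquad
R(t)=\sum_{x_2,\dots,x_k}\P_{\x}(\zeta\le t),
\]
\[
\omega(\tau,t)=\sum_{j=1}^{k-1}\rho_*(t)^{k-j}\,\frac{G_j(2\tau)}{\Lambda(\tau)}.
\]

\begin{lem}\label{lem:ring}
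\begin{enumerate}
\item[(a)] $G^{\x}(t)/\Lambda(t)\le\P_{\x}(\zeta\le t)\le G^{\x}(2t)/\Lambda(t)$.
\item[(b)] $R(t)\sim t/\Lambda(t)$.
\item[(c)] For $1\le j<k$ and any $x_1,\dots,x_j$, we have $\sum_{x_{j+1},\dots,x_k}\P_{\x}(\zeta\le\tau)\le G_j(2\tau)/\Lambda(\tau)$. For fixed $\delta>0$, we have $\omega(\delta t,t)\to2k!\gamma\delta/m$ as $t\to\infty$.
\item[(d)] For $t\ge1$ and each $i$, $\sum_{x_2,\dots,x_k}\E_{\x}\big[\max_{s\le t}|X_i(s)-x_i|;\ \zeta\le t\big]\le C\sqrt t\,R(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
For finite $\lambda$ the expected number of rings up to time $t$ is $\lambda G^{\x}(t)$. Decomposing at the first ring gives
\[
G^{\x}(t)=\E_{\x}[\Lambda(t-\zeta);\ \zeta\le t].
\]
The same identity holds for $\lambda=\infty$ by the strong Markov property. It implies (a). Summing it over $x_2,\dots,x_k$ gives $t\le R(t)\Lambda(t)$ and $(1+\delta)t\ge R(t)\Lambda(\delta t)$ for every $\delta>0$, whence (b).

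The first claim in (c) follows from (a) and H\"older's inequality. The term $j=1$ of $\omega(\delta t,t)$ has the stated limit. For $2\le j<k$ we have $G_j(2\delta t)\le C(t^{1-d(j-1)/2}+\ln t)$, so the $j$th term is at most $C(N(t)^{1-j}+t^{-\gamma}\ln t)\to0$.

In (d) we may take $i=1$, by symmetry and translation invariance. Let $F=\sum_{x_2,\dots,x_k}\P_{\x}(\zeta\le t\mid X_1)$. Then $\E F^2$ is the sum, over the starting points of two groups of $k-1$ walks, of the probability that both groups ring with $X_1$ by time $t$. Apply the Markov property at the earlier ring. Since the counting measure is invariant for the walks of the other group, $\E F^2\le2R(t)^2$. The Cauchy--Schwarz inequality gives (d).
\end{proof}

Part (c) will be used as follows. Suppose that a bounded number of given particles move among independent free particles of density at most $C\rho_*(t)$. Then the expected number of $k$-sets that contain particles of both kinds and ring during a time $\tau$ is at most $C\omega(\tau,t)$, wherever the given particles start.

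\subsection{A bound uniform in the initial configuration}

The idea of thinning out crowded boxes on increasing scales comes from \cite{BG,BL}. We need an exponential version of it.

\begin{lem}\label{lem:match}
Let $\tau$ be large, and let $n=\lceil N(\tau)\rceil$ particles start in a cube of side at most $\sqrt\tau$. Let $\nu$ be the largest number of disjoint $k$-sets among them that ring during $[\tau/2,\tau]$. Then $\E e^{-u\nu}\le\exp(-cun+u^2n/8)$ for all $u\ge0$.
\end{lem}

\begin{proof}
Let $V$ be the number of $k$-sets that ring in this interval. By \eqref{eq:heat} and Lemma \ref{lem:ring}(a), each set does so with probability at least $c\tau^{1-d(k-1)/2}/\Lambda(\tau)\ge cn^{1-k}$. Thus $\E V\ge cn$.

Let $U$ be the number of intersecting pairs of such sets. During $[\tau/2,\tau]$ the free particles have mean density at most $C\rho_*(\tau)$. Applying the Markov property at the earlier ring of a pair, we get $\E U\le C\omega(\tau,\tau)\E V\le C\E V$.

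Keep each ringing set with probability $q$, and delete one set from each intersecting pair that remains. This shows that $\nu\ge qV-q^2U$ for every $q\in[0,1]$, so $\E\nu\ge cn$.

Finally, attach the clock of each set to its member with the largest label. Then $\nu$ is a function of $n$ independent variables, and changing one of them changes $\nu$ by at most one. The bounded differences inequality \cite{McD} gives $\E e^{-u(\nu-\E\nu)}\le e^{u^2n/8}$.
\end{proof}

\begin{lem}\label{lem:upper}
There are $\kappa,K,t_*>0$ such that, for all $s\ge0$, $t\ge t_*$ and summable $g:\Z^d\to[0,\kappa]$,
\begin{equation}\label{eq:UB}
\E\big[e^{\langle g,\eta_{s+t}\rangle}\mid\F_s\big]\le\exp\big(K\rho_*(t)\|g\|_1\big).
\end{equation}
\end{lem}

\begin{proof}
By the construction and Fatou's lemma, it suffices to take $s=0$ and an arbitrary finite initial configuration $\eta$. Let $\mathcal C_t$ be the class of summable $f:\Z^d\to[0,\kappa_0]$ with $f(x)\le e^{|x-y|/\sqrt t}f(y)$ for all $x,y$. We claim that there are small $\kappa_0,\epsilon_0,c_0>0$ and a large $\tau_0$ such that
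\begin{equation}\label{eq:step}
\E_\eta e^{\langle f,\eta_\tau\rangle}\le\exp\big((1-c_0)\langle f,\eta\rangle+C\rho_*(\tau)\|f\|_1\big),\qquad f\in\mathcal C_t,\quad\tau_0\le\tau\le\epsilon_0t.
\end{equation}

Partition the lattice into cubes $B$ of side $\lfloor\sqrt\tau\rfloor$, and let $f_B=\min_Bf$. Split the particles in each cube into groups of size $n=\lceil N(\tau)\rceil$, leaving fewer than $n$ over. Every set that has rung contains a dead particle. So a group from $B$ contributes to $\langle f,\eta_\tau\rangle$ at most
\[
f_B(n-\nu)+\sum_i\big(f(X_i(\tau))-f_B\big)^+,
\]
where the sum is over its members. These bounds are independent for different groups. For each $i$,
\[
\E\exp\big(2(f(X_i(\tau))-f_B)^+\big)\le\exp(C\sqrt{\epsilon_0}\,f_B).
\]
By Lemma \ref{lem:match} and the Cauchy--Schwarz inequality, the exponential moment of the bound for one group is at most $\exp(f_Bn(1-c+\kappa_0+C\sqrt{\epsilon_0}))$. The particles left over in $B$, moved freely, give a factor at most $e^{Cf_Bn}\le\exp(C\rho_*(\tau)\sum_Bf)$. This proves \eqref{eq:step}.

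Next we show that, for $f\in\mathcal C_t$ with $t\ge1$,
\begin{equation}\label{eq:micro}
\E_\eta e^{\langle f,\eta_1\rangle}\le e^{C\|f\|_1}.
\end{equation}
This is trivial for $\lambda=\infty$. Otherwise let $\mathcal L$ be the generator and $H=e^{u^2\langle f,\eta\rangle}$, $0\le u\le1$. Then
\[
(\partial_u+\mathcal L)H\le H\sum_xf(x)\left(Cu\,\eta(x)-\frac\lambda2u^2\binom{\eta(x)}k\right)\le C\|f\|_1H,
\]
because $\binom jk\ge cj^2-C$. This gives \eqref{eq:micro}.

Fix $\epsilon<\min(\epsilon_0,c_0,1/2)$. Going backwards from time $t$, apply \eqref{eq:step} to $(1-c_0)^jf$ over consecutive intervals of length $\tau_j=\epsilon(1-\epsilon)^jt$, $j=0,1,\dots$. Stop at the first $J$ with $\tau_J<\tau_0$. The remaining time is $\tau_J/\epsilon\ge1$, so we can finish with \eqref{eq:micro}. By \eqref{eq:ratio},
\[
\ln\E_\eta e^{\langle f,\eta_t\rangle}\le C\|f\|_1\Big(\sum_{j<J}(1-c_0)^j\rho_*(\tau_j)+(1-c_0)^J\Big)\le C\rho_*(t)\|f\|_1,
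\]
where we also used $(1-c_0)^J\le\tau_0/(\epsilon t)\le C\rho_*(t)$.

For general $g$, ignore the reactions after time $t/2$. This bounds $\E e^{\langle g,\eta_t\rangle}$ by $\E\exp\langle p_{t/2}*(e^g-1),\eta_{t/2}\rangle$. The function $p_{t/2}*(e^g-1)$ is dominated by $f=Ct^{-d/2}e^{-|\cdot|/\sqrt t}*g$. We have $\|f\|_1\le C\|g\|_1$, and $f\in\mathcal C_{t/2}$ if $\kappa$ is small.
\end{proof}

We record three consequences. Taking $g=\kappa1_B$ gives, for $r\ge1$,
\begin{equation}\label{eq:box}
\P\big(\eta_{s+t}(B)\ge2rK\rho_*(t)|B|\ \big|\ \F_s\big)\le e^{-\kappa rK\rho_*(t)|B|}.
\end{equation}
Taking multiples of $p_{\sigma t}$ with $\sigma>0$ fixed gives, for large $t$,
\begin{equation}\label{eq:smooth}
\E\exp\frac{(p_{\sigma t}*\eta_t)(x)}{\rho_*(t)}\le e^K,\qquad
\P\big((p_{\sigma t}*\eta_t)(x)>2K\rho_*(t)\big)\le e^{-c_\sigma N(t)}.
\end{equation}
Finally, ignoring the reactions after time $t/2$ gives, for large $t$ and all $\x$,
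\begin{equation}\label{eq:fact}
\rho_n(\x;t)\le\E\prod_{i=1}^n(p_{t/2}*\eta_{t/2})(x_i)\le C_n\rho_*(t)^n.
\end{equation}

\section{Initial conditions and the absence of voids}

The following lemma is the only place where we use that the initial condition is ergodic and nonzero.

\begin{lem}\label{lem:void}
For every $\epsilon_1>0$ there are an integer $A\ge2$ and $b>0$ such that, for all large $n$,
\[
\P\Big(\eta_{A^{2n}}\big([0,2A^n)^d\big)\ge bN(A^{2n})\Big)\ge1-\epsilon_1.
\]
\end{lem}

We shall repeatedly use an elementary fact:
\begin{equation}\label{eq:tail}
X\ge0,\quad\E e^X\le e^\mu\quad\Longrightarrow\quad\P(X\ge x)\le\min\big(\mu/x,\,e^{\mu-x}\big).
\end{equation}

\subsection{Losses in a time window}

\begin{lem}\label{lem:window}
Put $c_1=\ln2/(k(1+2k^2))$. Let $s_0<s_1$, $1\le\tau\le L^2$ and $S\subset\{|x|\le rL\}$. Let $\mathcal A$ be an $\F_{s_0}$-measurable set of particles alive at time $s_0$. Call a member of $\mathcal A$ marked if it is alive and in $S$ at time $s_1$, and let $J$ be the number of marked particles that take part in a reaction during $(s_1,s_1+\tau]$. On the event that
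\begin{equation}\label{eq:dens}
(p_{s_1-s_0}*\eta_{s_0})(y)\le u\,\rho_*(L^2)\,e^{|y|/L}\quad\text{for all }y,
\end{equation}
we have
\[
\E[e^{c_1J}\mid\F_{s_0}]\le\exp\left(C_r\,u^{k-1}\,\frac{\tau}{L^2}\,\frac{\Lambda(L^2)}{\Lambda(\tau)}\,\bar M\right),\qquad
\bar M=\sum_{i\in\mathcal A}\P(X_i(s_1)\in S\mid\F_{s_0}).
\]
\end{lem}

In all applications $\tau/L^2$ is fixed and $L$ is large, so that $\Lambda(L^2)/\Lambda(\tau)\le2$.

\begin{proof}
For a $k$-set $I$ of particles alive at $s_0$, let $E_I$ be the event that $I$ rings in the window and that $X_i(s_1)\in S$ for some $i\in I\cap\mathcal A$. Let $\nu$ be the largest number of disjoint sets for which $E_I$ occurs. Given $\F_{s_0}$, the events of disjoint sets are independent. Counting all disjoint families, as in the Erd\H os--Tetali lemma \cite{ET}, gives
\[
\E[2^\nu\mid\F_{s_0}]\le e^\mu,\qquad\mu=\sum_I\P(E_I\mid\F_{s_0}).
\]
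Let $g$ be the left side of \eqref{eq:dens}. Let $\xi$ be the conditional mean density of the free trajectories of $\mathcal A$ at time $s_1$, restricted to $S$. Its total mass is $\bar M$. By Lemma \ref{lem:ring}(a),
\[
\mu\le\frac1{\Lambda(\tau)}\int_0^{2\tau}\sum_y(p_s*\xi)(y)\,(p_s*g)(y)^{k-1}ds\le C_r\,u^{k-1}\rho_*(L^2)^{k-1}\frac{\tau}{\Lambda(\tau)}\,\bar M.
\]
By \eqref{eq:def}, this has the required form.

It remains to compare $J$ with $\nu$. The conditional law of $J$ given $\F_{s_1}$ does not depend on the non-anticipating rule by which victims are chosen among the participants after $s_1$. Indeed, the occupation numbers of the marked particles that have not yet reacted, together with those of all other particles, form a Markov process whose rates do not involve that rule. We may therefore choose the rule.

Call a reaction in the window relevant if it involves a marked particle, and let $Z$ be the number of relevant reactions. In each of them, include among the victims a participant that has taken part in the largest number of earlier relevant reactions. If that number is $j$, the reaction shares a particle with at most $kj$ earlier relevant reactions. These victims are distinct, so their numbers $j$ add up to at most $kZ$. Hence at most $k^2Z$ pairs of relevant reactions intersect. By Tur\'an's theorem, at least $Z/(1+2k^2)$ of them are pairwise disjoint. Thus $J\le kZ\le k(1+2k^2)\nu$.
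\end{proof}

\subsection{Passing from one scale to the next}

The number of particles in a box does not by itself guarantee any survivors, since the particles may be grouped in $k$-tuples that are about to react. We therefore count only particles that are in no immediate danger.

Let $\delta,\epsilon>0$ be constants, to be fixed below. A finite set $\M$ of particles alive at time $l^2$ is \emph{calm} if the number $J$ of its members that take part in a reaction during $(l^2,(1+\delta)l^2]$ satisfies
\[
\E[e^{c_1J}\mid\F_{l^2}]\le e^{c_1\epsilon|\M|}.
\]
For a cube $B$ of integer side $l$, let $M(B)$ be the largest size of a calm set located in $B$ at time $l^2$. Clearly $M(B)\le\eta_{l^2}(B)$.

\begin{lem}\label{lem:scale}
One can choose $\delta,\epsilon,c_*>0$ so that the following holds. For every integer $A\ge2$ there are $h,c,C>0$ such that, if $l$ is large, $Q$ is a cube of side $L=Al$, and $M$ is the sum of $M(B)$ over the $A^d$ cubes of side $l$ that partition $Q$, then
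\[
\P\Big(M(Q)\ge\min\big(c_*M,\,hN(L^2)\big)\ \Big|\ \F_{l^2}\Big)\ge\max\Big(c_*,\ 1-Ce^{-cM}-Ce^{-cN(L^2)}\Big).
\]
\end{lem}

It is essential that $\delta$, $\epsilon$ and $c_*$ do not depend on $A$.

\begin{proof}
Take $Q=[0,L)^d$, and write $T=L^2$, $\br=\rho_*(T)$, $N=N(T)$. All probabilities are conditional on $\F_{l^2}$. We call an event negligible if its probability is at most $Ce^{-cN}$.

We need two constants that depend only on $d$. Let $c_2>0$ be a lower bound for the probability that a walk located in $Q$ at time $l^2$ stays in $\{|x|\le2L\}$ until time $T$ and is then in $Q$. Let $4c_3>0$ be a lower bound, for large $s$, for the probability that a walk started in a cube of side $\lfloor\sqrt s\rfloor$ is, after time $s$, in a prescribed cube of the same side that is equal or adjacent to it.

Set $\epsilon=c_2^2/128$ and $c_*=c_2/4$. The constant $\delta$, with $1/\delta$ an integer, is fixed at the end of Step 1. Put
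\[
\tau=\delta l^2/2,\qquad s_j=l^2+j\tau,\qquad w=(T-l^2)/\tau,\qquad Y(s)=N^{-1}\sum_xe^{-|x|/L}\eta_s(x).
\]
Then $s_w=T$, and the integer $w$ does not depend on $l$. Call $Q$ \emph{crowded} if $Y(s_j)>\beta$ for some $1\le j\le w-1$. The constant $\beta=\beta(A)>0$ is fixed in Step 2.

\smallskip
\emph{Step 1. For every $\beta>0$ there is $h>0$ such that the event that $Q$ is crowded and $M(Q)<hN$ is negligible.}

Let $\tau'=\tau/n'$, where $n'$ is a large integer depending on $A$ and $\beta$. Partition the lattice into small cubes $B$ of side $\lfloor\sqrt{\tau'}\rfloor$, with corners $x_B$. For the finitely many times $s\in l^2+\tau'\Z$ in $[s_1-\tau',T]$, let $\mathcal G_s$ be the event that
\[
\eta_s(B)\le2K\rho_*(s-l^2)\,|B|\,e^{|x_B|/(2L)}\quad\text{for all small cubes }B.
\]
By \eqref{eq:box}, its complement is negligible. On $\mathcal G_s$, the bounds \eqref{eq:ratio} and \eqref{eq:heat} give
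\begin{equation}\label{eq:us}
(p_{\tau'}*\eta_s)(y)\le u_s\,\br\,e^{|y|/L}.
\end{equation}
Here $u_s$ is bounded independently of $n'$, and $u_{T-\tau'}\le CK$ with $C$ depending only on $d$.

Suppose that $Y(s)>\beta$ for some $s=s_j$, and that $\mathcal G_s$ holds. For some $r=r(A,\beta)\ge1$, the small cubes not contained in $\{|x|\le rL\}$ contribute at most $\beta/2$ to $Y(s)$. Hence some small cube $B_0\subset\{|x|\le rL\}$ satisfies
\begin{equation}\label{eq:B0}
\eta_s(B_0)\ge c\beta\br|B_0|,
\end{equation}
with $c$ depending only on $d$. The number of possible pairs $(s,B_0)$ is bounded in $l$. We may therefore fix one and work on the event \eqref{eq:B0}.

Let $n=(T-s)/\tau'\ge n'$ and $t_i=s+i\tau'$. The distance from $B_0$ to the centre of $Q$ is $O(\sqrt{n'})$ small cubes. So for large $n'$ there are small cubes $B_0,B_1,\dots,B_n$ in $\{|x|\le rL\}$, consecutive ones being equal or adjacent, with $B_n\subset Q$. Let $\M_i$ be the set of particles alive at $t_i$ which were in $B_{i'}$ at time $t_{i'}$ for every $0\le i'\le i$. Let $M_i=|\M_i|$, and let $J_i$ be the number of members of $\M_i$ that react during $(t_i,t_{i+1}]$.

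Apply Lemma \ref{lem:window} from time $t_{i-1}$, with $S=B_i$ and $\mathcal A=\M_{i-1}$. For $i=0$ take $\mathcal A$ to be all living particles. In that case \eqref{eq:us} bounds $\bar M$ by a number $M_{-1}=C'\br|B_0|$. On $\mathcal G_{t_{i-1}}$ we obtain
\[
\E[e^{c_1J_i}\mid\F_{t_{i-1}}]\le\exp(C'M_{i-1}/n'),\qquad0\le i<n,
\]
where $C'$ does not depend on $n'$. By \eqref{eq:B0}, $M_0\ge c'M_{-1}$ for some $c'\in(0,c_3]$ that does not depend on $n'$ either. Take $n'$ so large that $2C'/(c_1n')\le c_3c'$.

As long as $M_{i-1}$ and $M_i$ are at least a constant multiple of $N$, Chernoff's bound and \eqref{eq:tail} show that, outside a negligible event,
\[
M_{i+1}\ge2c_3M_i-J_i\ge2c_3M_i-c_3c'M_{i-1}.
\]
By induction, $M_{i+1}\ge c_3M_i$ for all $0\le i<n$, outside a negligible event. In particular $M_n\ge hN$ for some $h>0$, and $M_n\ge c_3M_{n-1}$.

It remains to see that $\M_n$ is calm. Let $J$ count its members that react during $(T,(1+\delta)T]$, and let $X=\ln\E[e^{c_1J}\mid\F_T]$. Apply Lemma \ref{lem:window} from time $T-\tau'$, with $r=1$ and $u=CK$. On $\mathcal G_{T-\tau'}$ it gives
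\[
\E[e^X\mid\F_{T-\tau'}]\le\exp(C_0\delta M_{n-1}),
\]
where $C_0$ depends on none of $A,\beta,n',\delta$. Fix $\delta$ so that $2C_0\delta\le c_1\epsilon c_3$. By \eqref{eq:tail}, $X\le c_1\epsilon c_3M_{n-1}\le c_1\epsilon M_n$ outside a negligible event. This completes Step 1.

\smallskip
\emph{Step 2. The case when $Q$ is not crowded.}

We may assume $M\ge1$. Choose a largest calm set in each of the $A^d$ subcubes, and let $\M$ be their union. Let $Z$ be the number of members of $\M$ whose free trajectories stay in $S=\{|x|\le2L\}$ until $T$ and end in $Q$. Since $Z\le M$ is a sum of independent indicators with $\E Z\ge c_2M$,
\begin{equation}\label{eq:Z}
\P(Z\ge c_2M/2)\ge\max\big(c_2/2,\ 1-e^{-c_2M/8}\big).
\end{equation}

Let $J^{(0)}$ count the members of $\M$ that react during $(s_0,s_2]$. Calmness gives $\E J^{(0)}\le\epsilon M$ and, by H\"older's inequality, $\E\exp(c_1A^{-d}J^{(0)})\le\exp(c_1A^{-d}\epsilon M)$. Hence
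\begin{equation}\label{eq:J0}
\P(J^{(0)}\ge c_2M/8)\le\min\big(c_2/16,\ e^{-cM}\big).
\end{equation}

For $1\le j\le w-2$, let $J^{(j)}$ count the members of $\M$ that are alive and in $S$ at $s_{j+1}$ and react during $(s_{j+1},s_{j+2}]$. Let $\M'$ be the set of members of $\M$ that are alive and in $Q$ at time $T$, and let $J'$ count those of them that react during $(T,(1+\delta)T]$. Define
\[
V_j=c_1J^{(j)}1_{\{Y(s_j)\le\beta\}}\quad(1\le j\le w-2),\qquad
V_{w-1}=1_{\{Y(s_{w-1})\le\beta\}}\ln\E[e^{c_1J'}\mid\F_T].
\]
If $Y(s_j)\le\beta$, then $(p_\tau*\eta_{s_j})(y)\le C_A\beta\br e^{|y|/L}$ by \eqref{eq:heat}. Lemma \ref{lem:window} therefore gives $\E e^{V_j}\le\exp(C_A\beta^{k-1}M)$ for all $j$. By \eqref{eq:tail}, we can fix $\beta$ so small that
\begin{equation}\label{eq:V}
\P\Big(\max_jV_j\ge\frac{c_1\epsilon c_2M}{8w}\Big)\le\min\big(c_2/16,\ Ce^{-cM}\big).
\end{equation}

Suppose that the event in \eqref{eq:Z} occurs, those in \eqref{eq:J0} and \eqref{eq:V} do not, and $Q$ is not crowded. Then $|\M'|\ge Z-\sum_{j=0}^{w-2}J^{(j)}\ge c_2M/4$, and $\M'$ is calm. Thus $M(Q)\ge c_*M$.

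For large $l$ the negligible event of Step 1 has probability less than $c_2/8$. Adding up the probabilities proves both bounds of the lemma.
\end{proof}

\subsection{A submartingale across scales}

\begin{proof}[Proof of Lemma \ref{lem:void}]
Fix $\alpha\in(0,1]$, and choose $A$ so large that $\Gamma=c_*A^{2\gamma}/2$ satisfies $c_*\Gamma^\alpha\ge1$. Take $h$ from Lemma \ref{lem:scale}. Note that $h$ may be decreased at will. Put $t_n=A^{2n}$ and, for a cube $B$ of side $A^n$,
\[
z(B)=\min\left(1,\frac{M(B)}{hN(t_n)}\right).
\]
For a cube $Q$ of side $A^{n+1}$, let $\bar z(Q)$ be the average of $z$ over its $A^d$ subcubes. In the notation of Lemma \ref{lem:scale}, for large $n$,
\[
\frac{c_*M}{hN(t_{n+1})}\ge c_*\frac{\rho_*(t_n)}{\rho_*(t_{n+1})}\,\bar z(Q)\ge\Gamma\bar z(Q).
\]
If $\Gamma\bar z(Q)<1$, then $z(Q)\ge\Gamma\bar z(Q)$ with conditional probability at least $c_*$. If $\Gamma\bar z(Q)\ge1$, then $M\ge hN(t_{n+1})$, and $z(Q)=1$ with conditional probability at least $1-e_n$, where $e_n=Ce^{-cN(t_{n+1})}$. In both cases, if $\bar z(Q)>0$,
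\begin{equation}\label{eq:sub}
\E\big[(z(Q)/\bar z(Q))^\alpha\mid\F_{t_n}\big]\ge1-e_n.
\end{equation}
Since $N(t_n)\ge c\sqrt n$, the sum of the $e_n$ is finite.

Fix a cube $Q_*$ of side $A^{n_1}$. For $n\le n_1$, let $W_n$ be the average of $z$ over the cubes of side $A^n$ that partition $Q_*$. If $W_n>0$, then $W_{n+1}/W_n$ is at least a convex combination of the ratios $z(Q)/\bar z(Q)$, with $\F_{t_n}$-measurable weights proportional to $\bar z(Q)$. By concavity and \eqref{eq:sub}, $\E[W_{n+1}^\alpha\mid\F_{t_n}]\ge(1-e_n)W_n^\alpha$. Hence, for large $n_0$ and all $n_1\ge n_0$,
\begin{equation}\label{eq:iter}
\E[z(Q_*)^\alpha\mid\F_{t_{n_0}}]\ge W_{n_0}^\alpha\prod_{n\ge n_0}(1-e_n).
\end{equation}
We use this inequality twice.

First take $\alpha=1$, and call the corresponding ratio $A_1$. For every $l$, we have $M([0,l)^d)\ge1$ with positive probability. To see this, fix an initial configuration with a particle at the origin and $\sum_x\eta_0(x)e^{-|x|}<\infty$. The probability that walks from $0$ and $x$ meet within time $\delta l^2$ is at most $C_le^{-|x|}$. Given $\epsilon'>0$, choose a radius so large that, with probability at least $1/2$, the free particles starting outside it avoid the origin until time $l^2$ and satisfy $\sum_ie^{-|X_i(l^2)|}\le\epsilon'$. With positive probability the chosen particle stays at the origin, while the finitely many others move as far away as we please, without jumping onto the origin or ringing with it. For small $\epsilon'$ the chosen particle then forms a calm set.

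So $\E W_{n_0}$ is positive, and it does not depend on $n_1$. By \eqref{eq:iter}, $\E z(Q_*)$ is bounded below uniformly in $n_1$. Thus there is $q>0$ such that
\begin{equation}\label{eq:q}
\P\big(M([0,l)^d)\ge qN(l^2)\big)\ge q
\end{equation}
whenever $l$ is a sufficiently large power of $A_1$.

Now choose $\alpha$ so small that $q^\alpha>1-\epsilon_1/4$. Let $A$ be a sufficiently large power of $A_1$, and take $h\le q$. Fix $n_0$ so large that \eqref{eq:iter} holds with the product exceeding $1-\epsilon_1/4$, and that \eqref{eq:q} holds for $l=A^{n_0}$. Then $\E z(B)\ge q$ for cubes of side $A^{n_0}$.

Let $Q_*=v+[0,A^{n_1})^d$, where $v\in[0,A^{n_0})^d$ is chosen to maximize $W_{n_0}$. This choice is $\F_{t_{n_0}}$-measurable, so \eqref{eq:iter} still holds. The maximum is at least the average over $v$. By the ergodic theorem, this average converges to $\E z(B)\ge q$ as $n_1\to\infty$. Hence $\E z(Q_*)^\alpha\ge1-\epsilon_1/2$ for large $n_1$. As $z\le1$, it follows that
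\[
\P\big(z(Q_*)\ge(\epsilon_1/2)^{1/\alpha}\big)\ge1-\epsilon_1.
\]
This proves the lemma with $b=h(\epsilon_1/2)^{1/\alpha}$.
\end{proof}

\section{Solution of the rate equation}

Fix $0<\sigma<a<1/4$. Let $T\to\infty$, with $t_0\in[aT,T/4]$, and put
\[
\br=\rho_*(T),\qquad S=\sigma T,\qquad g_t=p_S*\eta_t.
\]
Let $v$ be the bounded solution on $\Z^d$ of
\begin{equation}\label{eq:pde}
\partial_tv_t=\Delta v_t-\frac\gamma T\,\br^{\,1-k}v_t^k,\qquad v_{t_0}=\min\big(g_{t_0},\,2K\rho_*(t_0)\big),
\end{equation}
where $\Delta$ is the lattice Laplacian.

\begin{lem}\label{lem:pde}
$\limsup_{T\to\infty}\br^{-1}\,\E|g_T(0)-v_T(0)|\le C_a\sigma$.
\end{lem}

\begin{proof}
In this proof constants may depend on $a$ but not on $\sigma$. The $o(1)$ terms are uniform in the time variables in $[t_0,T]$. As in \cite{BK1}, we compute the reaction rate by following the particles back over a time in which they rarely interact.

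Put $\tau=\sigma^3T$. By \eqref{eq:fact} and Lemma \ref{lem:ring}(b), the expected number of reactions per site in a subinterval of $[t_0,T]$ of length $u\ge\tau$ is at most
\begin{equation}\label{eq:rate}
C\br^{\,k}R(u)\le C\br\,u/T.
\end{equation}

Fix $t\in[t_0,T]$. Following $\langle p_{S+t-r},\eta_r\rangle$ from $r=t_0$ to $r=t$, we get
\begin{equation}\label{eq:duhamel}
g_t(0)=(p_{t-t_0}*g_{t_0})(0)-m\sum_{(r,x)}p_{S+t-r}(x)+\mathcal N,
\end{equation}
where the sum is over the times and places of the reactions in $(t_0,t]$. The term $\mathcal N$ is the final value of the sum of two martingales. One comes from the jumps, and the other from the deviations of the numbers of victims from $m$. By \eqref{eq:heat}, \eqref{eq:fact} and \eqref{eq:rate}, $\E\mathcal N^2\le C\br S^{-d/2}=o(\br^2)$.

Consider a window $[s,s+\tau]\subset[t_0+S,t]$, and write $\varphi=p_{S+t-s}$ and $g=g_{s-S}$. We claim that
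\begin{equation}\label{eq:claim}
\E\left|\sum_{(r,x):\,s\le r\le s+\tau}p_{S+t-r}(x)-\frac{R(\tau)}{k!}\langle\varphi,g^k\rangle\right|\le(C\sigma+o(1))\,\br\,\frac\tau T.
\end{equation}
We make four replacements, each with an error of this size.

(i) Replace $p_{S+t-r}$ by $\varphi$. This is allowed by \eqref{eq:rate} and translation invariance, since $\|p_{S+t-r}-\varphi\|_1\le C\sqrt{\tau/S}=C\sigma$.

(ii) Let $\mathcal E$ be the sum, over the $k$-sets $I$ that are alive at $s-S$ and ring in the window, of $\varphi$ at the site of their first ring in the window. Every reaction in the window is counted in $\mathcal E$. A term of $\mathcal E$ fails to be a reaction only if $I$ has also rung in $[s-S,s]$, or if another set, alive at $s-S$ and intersecting $I$, has rung since $s-S$ and no later than $I$.

Use \eqref{eq:fact} at time $s-S$, translation invariance and $\|\varphi\|_1=1$. Inclusion--exclusion in the first case, and the Markov property with Lemma \ref{lem:ring}(c) in the second, bound the expected total of these terms by
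\[
C\br^{\,k}\big(R(S)+R(\tau)-R(S+\tau)\big)+C\br^{\,k}R(S+\tau)\,\omega(\tau,T)\le o(\br)+C\sigma\br\,\tau/T.
\]
So the sum over reactions may be replaced by $\mathcal E$.

(iii) Given $\F_{s-S}$, the terms of $\mathcal E$ from disjoint sets are independent. The same count of intersecting pairs gives
\[
\E\,\mathrm{Var}(\mathcal E\mid\F_{s-S})\le C\|\varphi\|_\infty\,\br^{\,k}R(\tau)\big(1+\omega(\tau,T)\big)=o(\br^2).
\]
So $\mathcal E$ may be replaced by
\begin{equation}\label{eq:cond}
\E[\mathcal E\mid\F_{s-S}]=\frac1{k!}\sum_{\x,y}g^{(k)}(\x)\,\P_{\x}\big(\zeta\le\tau,\,X_1(\zeta)=y\big)\,\varphi(y).
\end{equation}
Here $g^{(k)}(\x)$ is the conditional mean number of ordered $k$-tuples of distinct particles, alive at $s-S$, whose free trajectories are at $\x$ at time $s$.

(iv) The product $\prod_ig(x_i)$ differs from $g^{(k)}(\x)$ by the terms with a repeated particle. Their total is at most $CS^{-d/2}\sum_i\prod_{j\ne i}g(x_j)$, which has mean $o(\br^{\,k})$. By \eqref{eq:heat} and \eqref{eq:UB}, $\|g(x)-g(y)\|_{L^k}\le C\br|x-y|/\sqrt S$. Hence
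\[
\E|g^{(k)}(\x)-g(y)^k|\le\br^{\,k}\Big(o(1)+CS^{-1/2}\sum_i|x_i-y|\Big).
\]
By Lemma \ref{lem:ring}(d), replacing $g^{(k)}(\x)$ by $g(y)^k$ in \eqref{eq:cond} costs at most $\br^{\,k}R(\tau)(o(1)+C\sqrt{\tau/S})$. For each $y$, the remaining sum of probabilities over $\x$ equals $R(\tau)$. This proves \eqref{eq:claim}.

By Lemma \ref{lem:ring}(b) and \eqref{eq:def}, $mR(\tau)/k!\sim\gamma\br^{\,1-k}\tau/T$. Integrate \eqref{eq:claim} over $s$ and divide by $\tau$. The intervals of length at most $2S$ at the two ends of $[t_0,t]$ contribute $O(\sigma\br)$, by \eqref{eq:smooth} and \eqref{eq:rate}. Then \eqref{eq:duhamel} becomes
\[
\E\left|g_t(0)-(p_{t-t_0}*g_{t_0})(0)+\frac\gamma T\,\br^{\,1-k}\int_{t_0}^t(p_{t-r}*g_r^k)(0)\,dr\right|\le(C\sigma+o(1))\br.
\]
The function $v$ satisfies this integral equation exactly, with initial value $v_{t_0}$, and $0\le v\le C\br$. By \eqref{eq:smooth},
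\[
\E|g_{t_0}(0)-v_{t_0}(0)|=o(\br),\qquad
\E|g_r(0)^k-v_r(0)^k|\le C\br^{\,k-1}\E|g_r(0)-v_r(0)|+o(\br^{\,k}).
\]
Translation invariance and Gronwall's inequality complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Fix $\epsilon_1>0$ and take $A$ and $b$ from Lemma \ref{lem:void}. Let $a<A^{-2}/4$, and choose $t_0$ of the form $A^{2n}$ in $[aT,A^2aT]$. The solutions of the equation in \eqref{eq:pde} that are constant in space are given by the flow
\[
\Phi_u(y)=\big(y^{1-k}+\br^{\,1-k}u/T\big)^{-\gamma}.
\]
By the comparison principle,
\begin{equation}\label{eq:vup}
v_T\le\br\,(1-A^2a)^{-\gamma}.
\end{equation}

In the lower bound, constants do not depend on $a$ or $\sigma$. Since $v\le2K\rho_*(t_0)$, the bound \eqref{eq:ratio} gives $\partial_tv\ge\Delta v-Cv/t_0$. Therefore $v_{2t_0}\ge c\,p_{t_0}*v_{t_0}$. Now $(p_{t_0}*v_{t_0})(0)$ differs from $(p_{t_0+S}*\eta_{t_0})(0)$ by $o(\br)$ in $L^1$, and $S\le t_0$. By Lemma \ref{lem:void} and \eqref{eq:heat},
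\[
\P\big(v_{2t_0}(0)\ge cb\rho_*(t_0)\big)\ge1-\epsilon_1-o(1).
\]
By Jensen's inequality, $u\mapsto p_u*\Phi_u(v_{2t_0})$ is a subsolution of \eqref{eq:pde}. Hence $\E v_T(0)\ge\E\Phi_T(v_{2t_0}(0))$, and
\begin{equation}\label{eq:vlow}
\liminf_{T\to\infty}\E v_T(0)/\br\ge(1-\epsilon_1)\big(1+Cb^{1-k}A^2a\big)^{-\gamma}.
\end{equation}

Choose first $\epsilon_1$ and then $a$ small. By \eqref{eq:vup} and \eqref{eq:vlow}, this makes $\limsup_T\E|v_T(0)/\br-1|$ as small as we like, uniformly in $\sigma<a$. Lemma \ref{lem:pde} then gives
\[
\lim_{\sigma\to0}\limsup_{T\to\infty}\E\big|(p_{\sigma T}*\eta_T)(0)/\rho_*(T)-1\big|=0.
\]
The expectation is nonincreasing in $\sigma$, by the semigroup property and translation invariance. So it tends to zero for every $\sigma>0$. The moment bound in \eqref{eq:smooth} upgrades this to \eqref{eq:hom}. Taking expectations gives $\rho(T)\sim\rho_*(T)$.

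The explicit forms follow from $\Lambda(t)\sim\ln t/(4\sqrt3\,\pi D)$ for $(k,d)=(3,1)$ and $\Lambda(t)\sim\ln t/(8\pi D)$ for $(k,d)=(2,2)$.
\end{proof}

\section{Correlation functions}

We first find the asymptotics of $\pi_{\x}(t)$, which is the probability that no $k$-subset of $n$ free walks rings by time $t$. For $k=d=2$ and $\lambda=\infty$, the next lemma is due to Cox, Merle and Perkins \cite{CMP}.

\begin{lem}\label{lem:pi}
Let $\x$ be as in Theorem \ref{thm:corr}, and let $\chi=\binom nk$. If $d(k-1)\ge3$, then $\pi_{\x}(\infty)>0$. If $d(k-1)=2$, then $(\ln t)^\chi\pi_{\x}(t)$ has a finite positive limit.
\end{lem}

\begin{proof}
With positive probability the walks get arbitrarily far from each other within unit time, without a ring. Indeed, they can move one at a time in the first coordinate direction, starting with the foremost. So positivity need only be checked for widely separated starting points. For $d(k-1)\ge3$ it follows from Lemma \ref{lem:ring}(a) and a union bound, because the Green function of a transient walk vanishes at infinity.

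Let $d(k-1)=2$. The relative positions of $k$ walks form an irreducible symmetric finite-range walk on $\Z^2$. By the local limit theorem and Lemma \ref{lem:ring}(a), a $k$-set of initial diameter $r\ge1$ rings by a large time $u$ with probability
\begin{equation}\label{eq:hit}
\frac{\ln^+(u/r^2)+O(1)}{\ln u}.
\end{equation}
Put $t_j=e^{j^2}$, $q=2\chi+2$ and $r_j=j^{-q}\sqrt{t_j}$. Consider three events:
\begin{enumerate}
\item[(1)] two walks are within distance $r_j$ at time $t_j$;
\item[(2)] two walks are at distance more than $j^q\sqrt{t_j}$ at time $t_j$;
\item[(3)] at some time after $t_j$, a $k$-set is at one site while a walk outside that set is within distance $r_j$ of some other walk.
\end{enumerate}
Each has probability $O(j^{-q})$, and for (1) the bound is uniform in $\x$. For (3), the expected time spent in such configurations is at most $C\int_{t_j}^\infty s^{-1}(r_j/\sqrt s)^d\,ds$. Every visit has mean duration bounded below, which gives the claim.

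Outside (1) and (2), formula \eqref{eq:hit} shows that a given $k$-set rings during $(t_j,t_{j+1}]$ with conditional probability $2/j+O(j^{-2}\ln j)$. Outside (3), at the first ring of one set in this interval every other $k$-set has diameter at least $r_j$. Such a set then rings by $t_{j+1}$ with conditional probability $O(1/j)$. The Bonferroni inequalities give
\begin{equation}\label{eq:rec}
\pi_{\x}(t_{j+1})=\pi_{\x}(t_j)\left(1-\frac{2\chi}j+O\Big(\frac{\ln j}{j^2}\Big)\right)+O(j^{-q}).
\end{equation}
Thus $a_j=j^{2\chi}\pi_{\x}(t_j)$ satisfies $a_{j+1}=a_j(1+O(j^{-2}\ln j))+O(j^{-2})$, and it converges to a finite limit. By monotonicity of $\pi_{\x}$, the function $(\ln t)^\chi\pi_{\x}(t)$ has the same limit.

The lower bound in \eqref{eq:rec} uses only (1), the upper bound in \eqref{eq:hit} and a union bound. It is therefore uniform in $\x$. Hence there is $j_0$ such that the limit is positive whenever $\pi_{\x}(t_{j_0})\ge1/2$. This holds for sufficiently separated starting points.
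\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
We use time reversal, as in \cite{BK1,LTZ}. Fix $0<\delta<1/4$, and put $\tau=\delta t$, $s=t-2\tau$ and $\br=\rho_*(t)$. Let $Z$ count the ordered $n$-tuples of distinct particles, alive at time $s$, whose free trajectories are at $\x$ at time $t$ and no $k$-subset of which rings during $[t-\tau,t]$.

At time $t-\tau$, the mean density of the free $n$-tuples at $\bm y$ is $\E\prod_i(p_\tau*\eta_s)(y_i)$ minus the terms with a repeated particle. The latter are $O(\tau^{-d/2}\br^{\,n-1})$. By \eqref{eq:hom}, this density is $(1+o(1))\rho_*(s)^n$, uniformly in $\bm y$. Reversing the trajectories and clocks, we find
\[
\E Z=(1+o(1))\,\rho_*(s)^n\,\pi_{\x}(\tau).
\]
Every tuple alive at $\x$ at time $t$ is counted by $Z$, so $\rho_n(\x;t)\le\E Z$.

A tuple counted by $Z$ can fail to be alive for two reasons. First, one of its $k$-subsets may ring during $[s,t-\tau]$. By \eqref{eq:fact} and time reversal, the expected number of such tuples is at most
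\[
C\br^{\,n}\big(\pi_{\x}(\tau)-\pi_{\x}(2\tau)\big).
\]
Second, a $k$-set alive at $s$, with members both inside and outside the tuple, may ring during $[s,t]$. Use \eqref{eq:fact} for the tuple together with the outside members, and reverse time. The outside members are then distributed according to the counting measure at all times. Split according to whether the ring occurs before or after the reversed time $t'=t^{\gamma/2}$. In the first case drop the condition that the tuple has no internal ring. In the second keep it only up to $t'$, and use the Markov property there. By Lemma \ref{lem:ring}(c), the expected number of such tuples is at most
\[
C\br^{\,n}\big(\omega(t',t)+\pi_{\x}(t')\,\omega(2\tau,t)\big).
\]

For large $t$ we have $\omega(t',t)\le C\br\,t'\le Ct^{-\gamma/3}$ and $\omega(2\tau,t)\le C\delta$. Lemma \ref{lem:pi} gives $\pi_{\x}(\tau)\sim\pi_{\x}(2\tau)\sim\pi_{\x}(t)$, $\pi_{\x}(t')\le C\pi_{\x}(t)$ and $t^{-\gamma/3}=o(\pi_{\x}(t))$. None of the constants depends on $\delta$. Therefore
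\[
\limsup_{t\to\infty}\left|\frac{\rho_n(\x;t)}{\rho_*(t)^n\,\pi_{\x}(t)}-(1-2\delta)^{-n\gamma}\right|\le C\delta.
\]
Letting $\delta\to0$ proves the first equivalence of the theorem. The second is Lemma \ref{lem:pi}.
\end{proof}

\end{document}
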